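\documentclass[12pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Transverse smoothing of $C^{1,0}$ foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{taut foliation, holonomy, flow box decomposition, resilient leaf, H\"older regularity}
\subjclass[2020]{Primary 57R30; Secondary 57K30, 37C85}

\begin{abstract}
Many constructions of taut foliations produce holonomy that is only continuous. The leaves of such a foliation can be smoothed, but the foliation need not be a limit of $C^2$ foliations.

We prove that, for every $\alpha<1$, a transversely oriented taut $C^{1,0}$ foliation of a rational homology sphere or of a closed hyperbolic 3-manifold is a $C^0$ limit of taut foliations of class $C^{1+\alpha}$. For these manifolds, the existence of a taut foliation is therefore independent of the degree of smoothness, from $C^0$ through every H\"older class $C^{1+\alpha}$ with $\alpha<1$. The proof smooths the holonomy on the skeleton of a flow box decomposition, carries the resulting defects along the leaves, and disperses them in a horseshoe.
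\end{abstract}

\maketitle

\section{Introduction}

The qualitative theory of codimension one foliations changes abruptly at class $C^2$. The theorems of Denjoy \cite{De}, Sacksteder \cite{Sa}, and Kopell \cite{Ko} hold with two derivatives and fail with one. Tsuboi \cite{Ts2} showed that some of the standard counterexamples persist in class $C^{1+\alpha}$ for every $\alpha<1$.

We call a foliation {\sl taut} if each point lies on a smooth closed transversal. Taut foliations are commonly built from sutured manifold hierarchies \cite{Ga}, branched surfaces \cite{Li}, or Denjoy blowup, and these methods often give no transverse differentiability at all. Accordingly, the conjectured relation between taut foliations, $L$-spaces, and left orders \cite{BGW} is usually stated for $C^0$ foliations. For the same reason, the approximation theorem of Eliashberg and Thurston \cite{ET} had to be proved again, by Kazez and Roberts \cite{KR2,KR3} and by Bowden \cite{Bo}. See \cite{Mas} for a recent survey.

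How much smoothness can be recovered? Along the leaves, all of it. Calegari \cite{Ca1} smoothed the leaves by an isotopy, and Kazez and Roberts \cite{KR} did so while barely moving the tangent planes. Much less is known across the leaves. Foliations with a non-degenerate continuous transverse measure can be made smooth \cite{KR}. Deroin, Kleptsyn, and Navas \cite{DKN} showed that one dimensional dynamics can be made Lipschitz by a change of coordinates. On the other hand, Brittenham, Naimi, and Roberts \cite{BNR} found graph manifolds that have $C^0$ foliations without compact leaves but no such $C^2$ foliation, and Kopell's lemma obstructs $C^2$ approximation in general \cite[\S1]{Bo}. This leaves the range between Lipschitz and $C^2$, beginning with the question of whether a manifold with a taut foliation has one of class $C^1$. A change of coordinates cannot always supply a derivative, by Thurston's stability theorem \cite{Th}. The foliation itself has to be perturbed.

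We answer this question for rational homology spheres and for hyperbolic manifolds. On these manifolds every transversely oriented taut $C^{1,0}$ foliation is a $C^0$ limit of taut $C^{1+\alpha}$ foliations, for every $\alpha<1$ (Corollary~\ref{taut}). In particular, the $L$-space conjecture has the same content for $C^0$, $C^1$, and $C^{1+\alpha}$ foliations. More generally, Theorem~\ref{main} gives such approximations on any closed oriented 3-manifold, provided that each minimal set supporting an invariant transverse measure contains a leaf of genus at least two. To our knowledge these statements are new even with $C^1$ in place of $C^{1+\alpha}$. We do not treat torus leaves or measured minimal sets with planar leaves.

Our starting point is the method of \cite{KR}: take convex combinations of graphs, first near the vertical edges of a flow box decomposition, then near the faces, and last in the boxes. In \cite{KR} the holonomy across each face is preserved, so that only the leaves become smooth. We smooth the holonomy too. The induction then runs until its last step, where a small, smooth, but nontrivial holonomy around each box blocks the extension. We move these defects along the leaves into finitely many horseshoes, where they are halved again and again until they disappear.

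Several other ideas are borrowed. Transport along leaves to a region with contracting holonomy is the scheme of \cite{ET,KR2}, and holonomy is pushed into cycles in a similar way in \cite{Li}. Cutting an isotopy into pieces that are stored in disjoint intervals is a device from the work of Mather \cite{Ma} and Tsuboi \cite{Ts1} on groups of diffeomorphisms. The weighted measure that lets $\alpha$ approach $1$ is that of \cite{DKN}.

Approximations are defined in \S~2. In \S~3 we confine the defects to finitely many flow segments and show how to move them. Horseshoes are introduced, and defects are absorbed, in \S~4. In \S~5 we find a horseshoe near any minimal set that has no invariant measure, and in \S~6 we perturb the foliation near the other minimal sets. The main results are in \S~7.

\section{Foliations, flows, and approximations}

Our terminology follows \cite{KR}. A foliation is $C^{1,0}$ if its leaves are $C^1$ and its tangent plane field is continuous. It is $C^{\infty,0}$ if, locally, its leaves are graphs of smooth functions whose derivatives all vary continuously from leaf to leaf. For $r=\infty$ or $r=1+\alpha$, it is $C^r$ if its foliation charts can be taken to be $C^r$ diffeomorphisms. Two foliations are {\sl $C^0$ close} if their tangent plane fields are uniformly close.

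\begin{thm}[\cite{Ca1}; Theorem 4.1 of \cite{KR}]\label{leafwise}
Every topological foliation of a closed 3-manifold is isotopic to a $C^{\infty,0}$ foliation. A $C^{1,0}$ foliation is isotopic to $C^{\infty,0}$ foliations that are arbitrarily $C^0$ close to it.
\end{thm}

\noindent{\bf Conventions:} The 3-manifold $M$ is closed, connected, and oriented. Foliations have codimension one and are transversely oriented, so their leaves are oriented. Until \S~7, $\F$ is a $C^{\infty,0}$ foliation of $M$ and $\Phi$ is a smooth flow positively transverse to it. We fix $0<\alpha<1$. Maps of intervals are increasing, and compactly supported maps are extended by the identity. A sequence of diffeomorphisms of an interval is {\sl small} if it tends uniformly to the identity and its supports lie in a fixed compact subset of the interior.
\smallskip

Let $S$ be a compact subsurface of a leaf. The map $(w,z)\mapsto\Phi_z(w)$ gives smooth coordinates near $S$. A {\sl family} over $S$ is a continuous function $\varphi(w,t)$, strictly increasing in the {\sl label} $t$, such that $\partial_w\varphi$ is continuous. The graphs $z=\varphi(\cdot,t)$ form a foliation. The family is called $C^r$ if $\varphi$ is $C^r$ and $\partial_t\varphi>0$, and then this foliation is $C^r$. We write $\varphi_n\to\varphi$ if both $\varphi_n$ and $\partial_w\varphi_n$ converge uniformly.

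A {\sl box}, or flow box, is an embedded region swept out by a family over a disk $D$, possibly with corners, whose graphs lie in leaves of $\F$. Using $(w,t)$ as coordinates, we write it as $D\times I$, and we call $t$ the {\sl height}. Every box, and every closed disk in a leaf, lies in the interior of a box.

\begin{definition}
An {\sl approximation of class $C^r$ near} a compact set $K$ is a sequence $\G_n$ of $C^r$ foliations, all defined on one open neighborhood of $K$, with the following property. Each point of the neighborhood is interior to a box, with family $\varphi$, in which $\G_n$ is given by $C^r$ families $\varphi_n\to\varphi$. If no class is named, $r=\infty$.
\end{definition}

We freely shrink the neighborhood and discard finitely many terms. For an approximation, $T\G_n\to T\F$ uniformly on $K$, and holonomy maps along a fixed leafwise path converge uniformly. Hence, over any part of a box where $\G_n$ has trivial holonomy, $\G_n$ is given by families that converge to the family of $\F$. Approximations near $K$ and $K'$ that agree near $K\cap K'$ combine to give an approximation near $K\cup K'$.

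We will often use the following {\sl averaging formula}. Cover $S$ by finitely many disks $D_i$ with connected intersections, and let $\rho_i$ be a subordinate smooth partition of unity. Given families $\varphi_i$ over $D_i$, and changes of label $\gamma_{ji}$ that satisfy the cocycle condition, set
\begin{equation}\label{average}
\psi_i(w,t)=\sum_j\rho_j(w)\,\varphi_j(w,\gamma_{ji}(t)).
\end{equation}
Then $\psi_j(w,\gamma_{ji}(t))=\psi_i(w,t)$, so the $\psi_i$ define a foliation with holonomy cocycle $\gamma$. It is $C^r$, or $C^{\infty,0}$, if the data are. Wherever the terms being averaged agree, nothing is changed. Finally, for any families $\chi_j$ and $\varphi$,
\begin{equation}\label{estimate}
\partial_w\Big(\sum\rho_j\chi_j-\varphi\Big)=\sum\rho_j\,\partial_w(\chi_j-\varphi)+\sum(\chi_j-\varphi)\,\partial_w\rho_j .
\end{equation}
So, for a fixed partition of unity, an average of families that tend to $\varphi$ also tends to $\varphi$.

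\begin{lemma}[Vertical interpolation]\label{vertical}
Let $\varphi$ be the family of a box $D\times I$. There are smooth families $\varphi_n\to\varphi$. If $C^r$ families $u_n\to\varphi$ are given for $t$ near $\partial I$, then there are $C^r$ families on $D\times I$ that tend to $\varphi$ and equal $u_n$ near $D\times\partial I$.
\end{lemma}

\begin{proof}
To get $\varphi_n$, mollify in $t$. For the second statement, fix a lower and an upper transition interval in $\Int I$ on which the $u_n$ are defined. Let $\theta_n\to\id$ be diffeomorphisms equal to $t+\epsilon_n$ on the lower interval and to $t-\epsilon_n$ on the upper one. Put $v_n(w,t)=\varphi_n(w,\theta_n(t))$. If $\epsilon_n\to0$ slowly enough, then $v_n>u_n$ on the lower interval and $v_n<u_n$ on the upper one. Let $\chi(t)$ increase from $0$ to $1$ on the lower interval and return to $0$ on the upper one. Then $\chi'(v_n-u_n)\ge0$, so $(1-\chi)u_n+\chi v_n$ has positive $t$-derivative.
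\end{proof}

The same proof, with $D$ a point, cuts off a diffeomorphism that is uniformly close to the identity. By repeatedly cutting off and dividing, we obtain {\sl fragmentation}: a small sequence of smooth diffeomorphisms of an interval covered by finitely many open intervals is a product of small sequences of smooth diffeomorphisms of those intervals.

\section{Flow boxes and defects}

The next proposition is a version of the damped coning of \cite{KR}.

\begin{prop}[Extension over a box]\label{extend}
Let $B=D\times I$ be a box and let $E\subset D$ be a compact subsurface, possibly empty. Suppose that an approximation of class $C^r$ is given near $(D\times\partial I)\cup(E\times I)$, and that it has trivial holonomy along loops in $E$. Then it extends to an approximation of class $C^r$ near $B$.
\end{prop}

\begin{proof}
Enlarge $B$ slightly. By Lemma~\ref{vertical} there are families $\varphi^0_n\to\varphi$ over $D$ that describe the given foliations near $D\times\partial I$. Near each component $E_j$ of $E$, the given foliations are described by families $\varphi^j_n$, which we label to agree with $\varphi^0_n$ over one point of $E_j$. Then $\varphi^j_n\to\varphi$, and $\varphi^j_n=\varphi^0_n$ for $t$ near $\partial I$. Take $\sum_j\rho_j\varphi^j_n$, where $\rho_j=1$ near $E_j$, and apply \eqref{estimate}.
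\end{proof}

\begin{definition}
A compact set $K\subset M$ is a {\sl defect set} if, for every open neighborhood $N$ of $K$, there is an approximation near $M\setminus N$. A {\sl pin} is a compact segment of the flow $\Phi$.
\end{definition}

\begin{lemma}[Moving a defect within a box]\label{move}
Let $K$ be a defect set, and let $B=D\times I$ be a box with $K\cap\partial B=\emptyset$. Let $I_1,\dots,I_m\subset\Int I$ be closed intervals whose interiors cover an interval containing the heights of all points of $K\cap B$. Let $w_1,\dots,w_m$ be distinct points of $\Int D$. Then
$$(K\setminus B)\cup\bigcup_j\big(\{w_j\}\times I_j\big)$$
is a defect set.
\end{lemma}

\begin{proof}
Choose small disjoint disks $d_j$ about the $w_j$. Let $\G_n$ be an approximation defined outside a very small neighborhood of $K$. It is enough to extend $\G_n$ from near $\partial B$ to $B\setminus\bigcup_j(\Int d_j\times\Int I_j)$.

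The holonomy $g_n$ of $\G_n$ around $\partial D$ tends to the identity. It is trivial at heights where $\G_n$ is defined over all of $D$. By fragmentation, $g_n$ is a product of smooth diffeomorphisms $g_{n,j}$, where $(g_{n,j})_n$ is small in $I_j$. Join the $d_j$ to $\partial D$ by disjoint slits that reach $\partial D$ in the order of this product. On $S=D\setminus\bigcup\Int d_j$, take the cocycle that changes labels by $g_{n,j}$ across the $j$-th slit. Near $\partial D$, the leaves of $\G_n$ can be labeled so as to realize this cocycle.

Now apply \eqref{average}. Near $\partial D$ use the families of $\G_n$. Elsewhere use smooth families $\varphi^0_n\to\varphi$ over $D$ that agree with $\G_n$ near $D\times\partial I$, as in Lemma~\ref{vertical}. The result is an approximation over $S$ that agrees with $\G_n$ near $\partial B$. Only the $j$-th slit comes near $d_j$. So near $\partial d_j$ the result equals $\varphi^0_n$ at all labels outside the support of $g_{n,j}$, and at those labels $\varphi^0_n$ extends it over $d_j$.
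\end{proof}

The points $w_j$ are at our disposal. We always choose them so that different pins lie on different orbits of $\Phi$.

\begin{prop}[Smoothing away from pins]\label{pins}
Let $Z$ be a finite, possibly empty, union of compact leaves, and suppose that there is an approximation near $Z$. Then there is a defect set that is a finite union of pins disjoint from $Z$.
\end{prop}

\begin{proof}
We first choose a flow box decomposition. Fix $\delta>0$ so that flow segments of length $2\delta$ are embedded. Choose finitely many smooth closed disks, in distinct leaves off $Z$, whose interiors meet every flow segment of length $\delta$. Let $H$ be the union of $Z$ and these disks. Adjust the boundary circles so that their projections to $H$, along flow segments of length at most $2\delta$, are in general position. The first return map of $\Phi$ to $H$ is then smooth off a finite graph. Subdivide the complementary regions into small polygons, again in general position. The flow segments from a polygon to its first return form a box, and these boxes cover $M$ and have disjoint interiors.

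The union $Y$ of the boundaries of the boxes is built from $H$ in two stages. First attach finitely many vertical edges, each with both ends on $H$. Then attach finitely many vertical rectangles, each with its top and bottom on $H$ and its sides on vertical edges.

There is an approximation near $H$, by hypothesis near $Z$ and by Lemma~\ref{vertical} near the disjoint disks. Extend it over each vertical edge by applying Proposition~\ref{extend} to a narrow box about the edge, with $E$ empty. Extend it over each rectangle in the same way, with $E$ a pair of disks corresponding to the two sides. This gives an approximation near $Y$. So there is a defect set contained in the interiors of the boxes, and Lemma~\ref{move} replaces its part in each box by one pin.
\end{proof}

\begin{prop}[Transport along leaves]\label{transport}
Let $K$ be a defect set that is a finite union of pins on distinct orbits. Let $U$ be an open set that meets every leaf through $K$. Then there is a defect set contained in $U$.
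\end{prop}

\begin{proof}
We move the pins into $U$ one at a time. Let $\tau$ be one of them. Each point of $\tau$ is interior to a disk in its leaf that meets $U$. So it is interior to a box $D\times I$ that contains a sub-box $d\times I\subset U$. By compactness, and by Lemma~\ref{move} applied to a narrow box about $\tau$, we may replace $\tau$ by finitely many pins, each interior to such a box.

Let $\tau'\subset\{w\}\times I$ be one of these. The other pins meet $D\times I$ over finitely many points of $D$, all different from $w$. Shrink $D$ to a disk that avoids these points but contains in its interior both $w$ and a point of $\Int d$. Lemma~\ref{move} now replaces $\tau'$ by a pin in $d\times I$ and leaves the other pins in place.
\end{proof}

\section{Horseshoes}

\begin{definition}
A {\sl horseshoe} is a pair of boxes $Q=D\times J$ and $P=[0,1]\times[-1,1]\times I$ that intersect exactly as follows. There are disjoint arcs $e_0,\dots,e_5\subset\partial D$ and disjoint closed intervals $J_1,\dots,J_5\subset\Int I$ such that
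\begin{enumerate}
\item the face $\{1\}\times[-1,1]\times I$ of $P$ lies in $e_0\times\Int J$, and
\item for $1\le i\le5$, the rectangle $\{0\}\times[-1,1]\times J_i$ of $P$ equals $e_i\times J$.
\end{enumerate}
\end{definition}

Leaving $Q$ through $e_i$ and returning through $P$ gives five holonomy maps $J\to\Int J$ with disjoint images. Two of them will disperse the defect. The other three give us the freedom to choose the derivatives of those two. The next lemma treats the two.

\begin{lemma}[Dispersing a diffeomorphism]\label{disperse}
Let $J'$ be a compact interval, and let $a,b:J'\to\Int J'$ be smooth embeddings with disjoint images. Suppose that, in some smooth coordinate on $J'$, both have derivative at least $\lambda=2^{-1/\alpha}$. Let $\Delta\subset\Int J'$ be a finite union of disjoint closed intervals that misses $a(J')\cup b(J')$, and let $g$ be a smooth diffeomorphism supported in $\Int\Delta$. For each $\ell\ge1$ there are $C^{1+\alpha}$ diffeomorphisms $v,v'$, supported in $\Int J'$, such that
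\begin{equation}\label{two}
v'v=g\,(ava^{-1})(bv'b^{-1}).
\end{equation}
They move no point farther than the largest of $2^{-\ell}|J'|$ and the numbers $\|\omega g\omega^{-1}-\id\|_\infty$, where $\omega$ is a positive word in $a,b$ of length less than $\ell$.
\end{lemma}

\begin{proof}
Words are positive, may be empty, and act by composition. The sets $\omega(\Delta)$ are pairwise disjoint. So among the $2^\ell$ words of length $\ell$ there is one, $\omega_0$, for which $\bigcup_\omega\omega\omega_0(\Delta)$ has measure at most $2^{-\ell}|J'|$.

Assign to each word an interval $S_\omega\subset[0,1]$, possibly a point, as follows. The empty word gets $[0,1]$, and $S_{a\omega}$, $S_{b\omega}$ are the left and right parts of a subdivision of $S_\omega$. If $\omega$ is a proper terminal segment of $\omega_0$, give all of $S_\omega$ to whichever of $a\omega,b\omega$ is again a terminal segment. Otherwise bisect. Then $|S_\omega|\le2^{\ell-|\omega|}$, and $S_\omega$ is a point unless $\omega$ is a terminal segment of $\omega_0$ or ends with $\omega_0$.

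Let $g^s=(1-s)\id+sg$. For $S_\omega=[s,s']$ put $\gamma_\omega=g^{s'}(g^s)^{-1}$, so that $\gamma_\omega=\gamma_{b\omega}\gamma_{a\omega}$. Define
$$v=\omega\gamma_{a\omega}\omega^{-1},\qquad v'=\omega\gamma_{b\omega}\omega^{-1}\qquad\text{on }\omega(\Delta),$$
and let both be the identity off these sets. On each $\omega(\Delta)$, both sides of \eqref{two} equal $\omega\gamma_\omega\omega^{-1}$, and elsewhere both are the identity. The bound on displacement follows from the choice of $\omega_0$ and the $S_\omega$.

It remains to check regularity. Work in the coordinate in which $Da,Db\ge\lambda$, and let $C$ denote constants independent of $\omega$. Let $\sigma$ be a component of $\Delta$. Let $\omega=c_k\cdots c_1$, and write $\omega_j=c_j\cdots c_1$ for $1\le j\le k$. The intervals $\omega_j(\sigma)$ are disjoint, so by the chain rule each $\log D\omega_j$ has oscillation at most $C$ on $\sigma$. Hence $D\omega_j\le C|\omega_j(\sigma)|$, and $\sum_jD\omega_j\le C$ on $\sigma$. Now
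$$D\log D\omega=D\log Dc_1+\sum_{j\ge2}\big((D\log Dc_j)\circ\omega_{j-1}\big)\,D\omega_{j-1}$$
is bounded by $C$ on $\sigma$, and the same holds for each $\omega_j$. Therefore $|D^2\omega_j|\le C\,D\omega_j$. Differentiating once more gives $|D^2\log D\omega|\le C$ on $\sigma$.

Let $\nu=\log Dv$ on $\omega(\sigma)$, and put $\gamma=\gamma_{a\omega}$. Then $\|\gamma-\id\|_{C^2}\le C2^{-k}$, and
$$\nu\circ\omega=\log D\gamma+(\log D\omega)\circ\gamma-\log D\omega .$$
So $\nu\circ\omega$ has $C^1$ norm at most $C2^{-k}$. Since $D\omega\ge\lambda^k$, we get $|\nu|\le C2^{-k}$ and $|D\nu|\le C(2\lambda)^{-k}$. Interpolating between these bounds, the $\alpha$-H\"older constant of $\nu$ on $\omega(\sigma)$ is at most
$$C2^{-k}\lambda^{-k\alpha}=C.$$
Also $\nu$ vanishes at the ends of $\omega(\sigma)$. Extended by zero off all these intervals, $\nu$ is therefore $\alpha$-H\"older on $J'$. As $v$ preserves each interval, it is a primitive of $e^\nu$, and so it is $C^{1+\alpha}$. The same argument applies to $v'$.
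\end{proof}

\begin{prop}[The horseshoe equation]\label{five}
For $1\le i\le5$, let $a_{i,n}:J\to\Int J$ be smooth embeddings. Suppose they converge uniformly, as $n\to\infty$, to topological embeddings $a_{i,\infty}:J\to\Int J$ with disjoint images. Let $g_n$ be a small sequence of smooth diffeomorphisms of $J$. Then there are small sequences $u_{i,n}$ of $C^{1+\alpha}$ diffeomorphisms of $J$ such that, for large $n$ and with $n$ omitted,
\begin{equation}\label{fiveeq}
u_5u_4u_3u_2u_1\,g=\prod_{i=1}^5a_iu_ia_i^{-1}.
\end{equation}
\end{prop}

\begin{proof}
The factors on the right have disjoint supports, so they commute. Choose a compact interval $J'\subset\Int J$ whose interior contains all the $a_{i,\infty}(J)$. Let $A$ and $B$ be the restrictions of $a_{2,\infty}$ and $a_{4,\infty}$ to $J'$.

We first approximate $A$ and $B$ by maps that satisfy the derivative bound of Lemma~\ref{disperse}. Since $2\lambda<1$, the measure
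$$m=\sum_\omega\lambda^{|\omega|}\,\omega_*(\mathrm{Leb}|_{J'}),$$
summed over positive words in $A,B$, is finite. It has no atoms, it has full support, and $m(A(E))\ge\lambda m(E)$ for each Borel set $E$. Let $\theta$ be its distribution function, a homeomorphism onto an interval. Then $\theta A\theta^{-1}(t)-\lambda t$ is nondecreasing. So $\theta A\theta^{-1}$ is a uniform limit of smooth maps $\hat A_n$ with derivative at least $\lambda$. Let $\theta_n\to\theta$ be smooth diffeomorphisms, and set $A_n=\theta_n^{-1}\hat A_n\theta_n$. Define $B_n$ in the same way. Then $A_n\to A$ and $B_n\to B$, and both have derivative at least $\lambda$ in the coordinate $\theta_n$.

The smooth embeddings $a_{2,n}^{-1}A_n$ and $a_{4,n}^{-1}B_n$ of $J'$ tend to the identity. Extend them to small sequences $\kappa_n$ and $\kappa'_n$ of smooth diffeomorphisms of $J$. Omitting $n$, put
$$u_1=\kappa g^{-1},\quad u_2=\kappa v\kappa^{-1},\quad u_3=\kappa'\kappa^{-1},\quad u_4=\kappa'v'\kappa'^{-1},\quad u_5=\kappa'^{-1},$$
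where $v$ and $v'$ are to be supported in $J'$. Equation \eqref{fiveeq} becomes
$$v'v=\tilde g_n\,(A_nvA_n^{-1})(B_nv'B_n^{-1}),\qquad \tilde g_n=\prod_{i=1,3,5}a_iu_ia_i^{-1}.$$
The map $\tilde g_n$ is smooth, does not involve $v$ or $v'$, and tends to the identity. It is supported in the interior of $\Delta=\bigcup_{i=1,3,5}a_{i,n}(J)$, which misses $A_n(J')\cup B_n(J')$ for large $n$. So Lemma~\ref{disperse} applies. For each fixed word $\omega$ in $A_n,B_n$, we have $\omega\tilde g_n\omega^{-1}\to\id$ uniformly. If $\ell=\ell_n$ tends to infinity slowly enough, then $v$ and $v'$ tend to the identity.
\end{proof}

\begin{prop}[Filling horseshoes]\label{fill}
Let $(P_j,Q_j)$ be finitely many disjoint horseshoes, and suppose that $\bigcup_j\Int Q_j$ contains a defect set. Then there is an approximation of class $C^{1+\alpha}$ on all of $M$.
\end{prop}

\begin{proof}
Let $\G_n$ be an approximation near $M\setminus\bigcup_j\Int Q_j$. We describe the construction in one horseshoe $(P,Q)$, and we omit $n$.

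Choose $w_0\in\partial D$ and renumber the arcs so that, going around $\partial D$ from $w_0$, one crosses $e_1,\dots,e_5,e_0$ in this order. Label the leaves of $\G$ in $\partial D\times J$ by continuing them from the fiber over $w_0$, and let $g$ be the holonomy of a full turn. Since $\G$ is defined near $D\times\partial J$, the maps $g$ form a small sequence.

In $P$, let $\G$ be given by the family $\varphi(x,y,t)$. Comparing the two systems of labels gives smooth embeddings $h_i:J\to I$ on $e_i\times J$, and $p:I\to J$ on the face $x=1$. The maps $a_i=ph_i$ satisfy the hypotheses of Proposition~\ref{five}. Let $u_i$ solve \eqref{fiveeq}, and put
$$f=\prod_{i=1}^5h_iu_ih_i^{-1}.$$
These maps form a small sequence of $C^{1+\alpha}$ diffeomorphisms of $I$, supported in a fixed compact subset of $\bigcup\Int J_i$.

Let $\rho(y)$ be smooth and monotone, equal to $0$ near $-1$ and to $1$ near $1$. Prolong $P$ slightly in the $x$ direction, and on it replace $\varphi$ by
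$$(1-\rho(y))\,\varphi(x,y,t)+\rho(y)\,\varphi(x,y,f(t)).$$
This does not change the foliation near $y=\pm1$, or at labels outside the support of $f$. Both ends of the modified region therefore lie in $\Int Q$. By \eqref{estimate}, we obtain an approximation of class $C^{1+\alpha}$ near $M\setminus\bigcup_j\Int Q_j$.

A leaf of the new foliation that crosses $P$ from $y=-1$ to $y=1$ has its label changed by $f$. The leaves are oriented, so $\partial D$ crosses $P$ in one direction along $e_1,\dots,e_5$ and in the opposite direction along $e_0$. Choose the sign of $y$ so that the first direction is increasing. The new holonomy around $\partial D$ is then
$$g\,(pf^{-1}p^{-1})\,u_5u_4u_3u_2u_1 .$$
Since $pfp^{-1}=\prod a_iu_ia_i^{-1}$, equation \eqref{fiveeq} says that this is the identity. Proposition~\ref{extend}, with $E$ a thin collar of $\partial D$, extends the approximation over $Q$.
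\end{proof}

\section{Resilient leaves}

\begin{definition}
A leaf $L$ is {\sl simply resilient} if it contains a simple closed curve $\gamma$ with the following property. There is a flow segment, on either side of $L$ and identified with $[0,1]$ so that $0\in\gamma$, on which the holonomy $h$ of $\gamma$ is defined, such that $h(t)<t$ for $0<t\le1$ and $L$ meets $(0,1)$.
\end{definition}

The segment can be shortened at will. The leaves whose closures contain $L$ are exactly those that meet $(0,1)$, so their union is open. We say that these leaves {\sl accumulate} on $L$.

\begin{lemma}[Constructing a horseshoe]\label{build}
Let $L$ be simply resilient. There is a compact set $C\subset L$ such that every neighborhood of $C$ in $M$ contains a horseshoe $(P,Q)$ with $L\cap\Int Q\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $A\subset L$ be a closed annular neighborhood of $\gamma$, and shorten the segment so that the construction below takes place in an embedded flow collar of $A$. Let $\tilde A$ be a half-infinite strip in the universal cover of $A$, running in the contracting direction. Lifting along the flow to the leaf through $t$ gives a map $\Theta(\cdot,t)$ of $\tilde A$ into that leaf. Advancing one turn replaces $t$ by $h(t)$.

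Choose $t_0\in L\cap(0,1)$. The strip $\Sigma=\Theta(\tilde A\times\{t_0\})$ is properly embedded in $L$ and is disjoint from $A$. Its closure in $M$ is $\Sigma\cup A$. As $L$ is connected, it contains a band $\beta=[0,1]\times[-1,1]$ that meets $\Sigma\cup A$ only in its ends, with the end $x=0$ on $\partial A$ and the end $x=1$ on $\partial\Sigma$.

Choose a closed interval $J$ about $t_0$ so short that the intervals $h^k(J)$ are disjoint. Then $\Theta$ embeds $\tilde A\times J$ as a spiral. As $J$ shrinks, the closure of the spiral tends to $\Sigma\cup A$. Thicken $\beta$ to a box $P=\beta\times I$, with $L$ at an interior height. If $J$ is short, and $I$ is shorter still, then $P$ meets the spiral only in its two end faces. The face $x=1$ lies in the side of the spiral, at heights in $\Int J$. The $k$-th turn of the spiral meets the face $x=0$ at the heights $h^k(J)\cap I$.

Choose the ends of $I$ outside all the $h^k(J)$. Then $h^k(J)$ is disjoint from $I$ for $k<k_0$, and lies in $\Int I$ for $k\ge k_0$, where $k_0$ is large when $I$ is short. Let $Q$ be the initial part of the spiral that contains the face $x=1$ and exactly five of these rectangles. Then $(P,Q)$ is a horseshoe. It lies as near as we please to the compact set $\Sigma\cup A\cup\beta$, which we take as $C$.
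\end{proof}

Here compactness of $C$ refers to the topology of $M$. In particular, distinct simply resilient leaves have disjoint horseshoes.

\begin{thm}\label{machine}
Let $Z$ be a finite, possibly empty, union of compact leaves of $\F$. Suppose that there is an approximation near $Z$, and that every leaf not in $Z$ accumulates on a simply resilient leaf. Then $\F$ is a $C^0$ limit of $C^{1+\alpha}$ foliations.
\end{thm}

\begin{proof}
Let $K$ be the union of pins given by Proposition~\ref{pins}. By compactness, there are finitely many distinct simply resilient leaves $L_j$ such that every leaf through $K$ accumulates on one of them. Lemma~\ref{build} gives disjoint horseshoes $(P_j,Q_j)$, and every leaf through $K$ meets $\bigcup_j\Int Q_j$. Apply Propositions~\ref{transport} and~\ref{fill}.
\end{proof}

Call a minimal set {\sl measured} if it is the support of a nonzero invariant transverse measure. Compact leaves are measured. The next proposition is a topological relative of Sacksteder's theorem \cite{Sa}. Its proof uses the counting argument familiar from the construction of Haar measure.

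\begin{prop}\label{dichotomy}
A minimal set $X$ that is not measured contains a simply resilient leaf.
\end{prop}

\begin{proof}
Since $X$ is not a compact leaf, it meets each open flow segment in a set without isolated points. Let $J_n$ be closed flow segments that shrink to a point $x\in X$ and contain $x$ in their interiors. For a closed flow segment $\sigma$, let $N_n(\sigma)$ be the supremum of the number of disjoint images of $J_n$ in $\sigma$ under the holonomy pseudogroup. This function is monotone and holonomy invariant, and it vanishes on segments that miss $X$. When a segment is cut in two, it is additive up to an error of at most $1$.

Fix a segment $\sigma_0$ whose interior meets $X$. Any $\sigma$ can be cut into finitely many pieces, each of which misses $X$ or is carried into $\sigma_0$ by holonomy. So $N_n(\sigma)\le C_\sigma(N_n(\sigma_0)+1)$. The leaf of $x$ meets $\Int\sigma_0$ infinitely often, so $N_n(\sigma_0)\to\infty$. Suppose that every $N_n(\sigma_0)$ is finite. Then an ultrafilter limit of $N_n(\sigma)/N_n(\sigma_0)$ is a finite, additive, invariant function of $\sigma$, equal to $1$ on $\sigma_0$. The associated Stieltjes measures form a nonzero invariant transverse measure supported on $X$, contrary to assumption.

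So some $J=J_n$ has arbitrarily short images in $\sigma_0$. They accumulate at a point of $X$. By minimality, $J$ can then be mapped by holonomy into any open segment that meets $X$. Choose a holonomy map $h:J\to\Int J$ whose image lies below some point $y\in X\cap J$. The points $h^k(y)\in X$ decrease to a fixed point $z\in X$.

Thus some loop in the leaf of $z$ has holonomy that moves points of $X$ arbitrarily near $z$. The loops whose holonomy fixes all points of $X$ near $z$ form a normal subgroup, and the fundamental group of a surface is normally generated by simple closed curves. So some simple closed curve $\gamma$ in this leaf has holonomy $h'$ that moves points of $X$ arbitrarily near $z$.

Take such a point $y'$ very near $z$, and orient $\gamma$ so that $h'$ moves $y'$ toward $z$. Its iterates converge to a fixed point $z'\in X$, and $\gamma$ lifts to a simple closed curve through $z'$. The leaf of $z'$ is dense in $X$, and the open segment between $z'$ and $y'$ contains the point $h'(y')$ of $X$. So that leaf meets this segment, and it is simply resilient.
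\end{proof}

\section{Measured minimal sets}

In this section we perturb $\F$ near its measured minimal sets. All perturbations are of the following kind.

\begin{lemma}[Changing holonomy in a thin region]\label{thin}
Let $S$ be a compact connected subsurface of a leaf, and fix generators of $\pi_1S$. Given $\epsilon>0$, there is a short flow segment $T$ about the base point with the following property. Change the holonomy maps of the generators within $T$, keeping the surface relation if $S$ is closed, and keeping the holonomy along $\partial S$ if $\partial S$ is a single circle. Then the new maps are realized by a $C^{\infty,0}$ foliation that is transverse to $\Phi$ and $\epsilon$ close to $\F$. It differs from $\F$ only in a thin region over $S$, at labels where the changes affect the transition maps.
\end{lemma}

\begin{proof}
Fix a cover of $S$ by disks and a partition of unity. Write the transition maps of $\F$ as words in the generators, and let $\gamma_{ji}$ be the same words in the new maps. If $S$ has boundary, arrange that the transition maps near $\partial S$ involve only the boundary loop, so that they are unchanged. Apply \eqref{average} to the families of $\F$. Only a set of labels that shrinks with $T$ is affected. At these labels all the families, and their $w$-derivatives, are uniformly small, because $S$ is the graph $z=0$. By \eqref{estimate}, the new tangent planes are close to the planes $z=\mathrm{const}$, and so are those of $\F$.
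\end{proof}

We will create resilience as follows. Suppose that one generator has holonomy $c$, with $c(t)<t$ on an open interval $O$. Choose a homeomorphism $q$, compactly supported in $O$, and points $t_0<t_1$ in $O$ such that $q(t_0)=t_0$, $q(t)<t$ on $(t_0,t_1]$, and $(t_0,t_1)$ contains an interval $[c(s),s]$. We call $q$ a {\sl trap} for $c$. If $q$ is the holonomy of a simple closed curve, then the leaf through $t_0$ is simply resilient, since the $c$-orbit of $t_0$ meets $[c(s),s]$. Every leaf that meets $[c(s),s]$ accumulates on it.

We also use two standard facts. Two homeomorphisms of an open interval that move every point down are conjugate. A compactly supported homeomorphism of an open interval is a commutator $[a,b]=aba^{-1}b^{-1}$ of two such homeomorphisms.

\begin{lemma}[An isolated side of a compact leaf]\label{side}
Let $\Sigma$ be a compact leaf of genus at least two. Suppose that on one side, parametrized by $[0,\delta]$, its holonomy has no common fixed point in $(0,\delta]$. After a $C^0$ small change of $\F$ in an arbitrarily thin collar on that side,
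\begin{enumerate}
\item the holonomy sufficiently near $\Sigma$, on that side, factors through a homomorphism $\pi_1\Sigma\to\mathbb Z$, and
\item all leaves that meet $(0,\delta]$ accumulate on a simply resilient leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_i,b_i$ be the holonomy maps of standard generators, so that $\prod[a_i,b_i]=\id$ near $0$. Fix a small $x>0$. Among the $a_i^{\pm1}$ and $b_i^{\pm1}$, let $c$ minimize $c(x)$. Then $c(x)<x$. The handles can be permuted cyclically, and the substitution $(a,b)\mapsto(b,a^{-1})$ replaces $[a,b]$ by a conjugate. So, after conjugating the other generators, we may assume that $c=a_1$ and that $d=b_1$ satisfies $c(x)\le d^{\pm1}(x)$. Only finitely many systems of generators arise in this way, so Lemma~\ref{thin} applies once $x$ is small. The relation reads
$$dcd^{-1}=Wc,\qquad W=\prod_{i\ge2}[a_i,b_i].$$

Put $m=\min(x,d(x))$. We have $c<\id$ on $[c(x),x]$, and this interval contains both $[m,x]$ and $d^{-1}([m,d(x)])$. Hence $c<\id$ on $[m,x]$, and $Wc<\id$ on $[m,d(x)]$.

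For $i\ge2$, change $a_i$ and $b_i$ very near $0$ so that they are the identity on some $[0,\eta]$. Do this so that the new product $W'$ agrees with $W$ above $c(m)$. Next replace $c$ by a homeomorphism $c'$ that agrees with $c$ above $m$ and satisfies $c'<\min(\id,W'^{-1})$ on $(0,m]$. This is possible because the inequality holds at $m$. Now $c'<\id$ on $(0,x]$, $W'c'<\id$ on $(0,d(x)]$, and $W'c'=Wc$ above $m$. So $d$ extends, from its values above $x$, to a homeomorphism $d'$ that satisfies $d'c'=W'c'd'$. The surface relation holds again.

Near $0$, the map $d'$ commutes with $c'$. Change $d'$ very near $0$ so that it becomes the identity in a neighborhood of $0$. The resulting error in the relation is compactly supported in $(0,\eta)$. Write it as a commutator of maps compactly supported in $(0,\eta)$, and use these as $a_2$ and $b_2$ on that interval. There is now an interval $(0,\eta')$ on which every generator but $c'$ is the identity. On it, let $a_2$ be a trap for $c'$. The relation is preserved, since $b_2=\id$ there, and (1) holds.

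The generators are unchanged above $x$, and $c'$ has no fixed point in $(0,x]$. So there is still no common fixed point in $(0,\delta]$, and every orbit accumulates at $0$. In particular, every orbit meets $(0,\eta')$, and (2) follows.
\end{proof}

The next proof uses two facts about $C^{\infty,0}$ foliations of closed manifolds. The union of the compact leaves is compact \cite{HH}, and only finitely many minimal sets are not compact leaves \cite[\S2]{Bo}. Its first step is the usual reduction to finitely many compact leaves \cite{ET,Bo}.

\begin{prop}\label{prepare}
Suppose that every measured minimal set of $\F$ contains a leaf of genus at least two. Then $\F$ is arbitrarily $C^0$ close to a $C^{\infty,0}$ foliation that satisfies the hypotheses of Theorem~\ref{machine}.
\end{prop}

\begin{proof}
{\sl Compact leaves.} Let $\Sigma$ be a compact leaf. On each side, either the holonomy has common fixed points accumulating at $0$, or that side is as in Lemma~\ref{side}. In the first case, the fixed points give compact leaves parallel to $\Sigma$. In the second, all leaves sufficiently near $\Sigma$ on that side accumulate on it. So $\Sigma$ lies in a product region, bounded by compact leaves and possibly equal to $\Sigma$, that is a neighborhood of $\Sigma$ in the union of the compact leaves. Take this region thin enough for Lemma~\ref{thin}, and disjoint from the other kinds of minimal set.

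Finitely many of these regions cover the compact leaves. Let $Z$ be the union of their boundary leaves. It cuts their union into open {\sl blocks}, each a thin product. In each block, replace the holonomy as follows: $a_1$ moves every interior point down, $a_2$ is a trap for $a_1$, and the other generators are trivial. Each side of a leaf of $Z$ that does not face a block is as in Lemma~\ref{side}. Apply that lemma there, in disjoint thin collars.

{\sl Other measured minimal sets.} Let $X$ be one of these, with measure $\mu$. Since the leaves of $X$ are recurrent, $\mu$ has no atoms. Choose a genus two subsurface $S$, with one boundary circle, in a leaf of $X$. A holonomy map of $S$ fixes the base point and preserves $\mu$. So it fixes each nearby point of $X$ that is approached by $X$ from both sides. These points are dense, so it fixes all nearby points of $X$. Thus there is an arbitrarily short segment $J$, invariant under the holonomy of $S$, whose interior meets $X$.

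Let $W$ be the holonomy of $\partial S$ on $J$. Choose $c<\min(\id,W)$ on $\Int J$. Then $c$ and $W^{-1}c$ are conjugate, so $W=[c,d]$ for some $d$. On $J$, replace the four generators by $c$, $d$, a trap for $c$, and the identity. The boundary holonomy is unchanged, so Lemma~\ref{thin} applies. Choose these regions disjoint from one another, from the earlier ones, and from the minimal sets that are not measured.

{\sl The hypotheses.} Let $\F'$ be the resulting foliation. A leaf of $\F'$ that enters a block, a collar, or a region $S\times\Int J$ accumulates on a simply resilient leaf, by construction. Any other leaf not in $Z$ is a leaf of $\F$, and its closure contains a minimal set $X$ of $\F$. This $X$ is not measured, or the leaf would enter one of those regions. So $\F'=\F$ near $X$, and Proposition~\ref{dichotomy} applies.

Finally, near a leaf of $Z$, the holonomy on each side is given by powers of one homeomorphism, $c_+$ or $c_-$. Approximate $c_\pm$ uniformly by smooth maps that are the identity near $0$. The same powers of these maps form a smooth cocycle on both sides at once. Apply \eqref{average} to this cocycle and to the mollified families of $\F'$. The result is an approximation of $\F'$ near $Z$.
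\end{proof}

\section{Taut foliations as limits of $C^{1+\alpha}$ foliations}

\begin{thm}\label{main}
Let $\F$ be a transversely oriented $C^{1,0}$ foliation of a closed oriented 3-manifold. Suppose that every minimal set that supports an invariant transverse measure contains a leaf of genus at least two. Then, for every $\alpha<1$, $\F$ is a $C^0$ limit of foliations of class $C^{1+\alpha}$.
\end{thm}

\begin{proof}
The hypothesis is invariant under isotopy, so by Theorem~\ref{leafwise} we may take $\F$ to be $C^{\infty,0}$. Apply Proposition~\ref{prepare}, and then Theorem~\ref{machine}.
\end{proof}

\begin{cor}\label{taut}
Let $M$ be a rational homology sphere or a closed oriented hyperbolic 3-manifold, and let $\alpha<1$. Every transversely oriented taut $C^{1,0}$ foliation of $M$ is a $C^0$ limit of taut $C^{1+\alpha}$ foliations.
\end{cor}

\begin{proof}
Tautness is a $C^0$ open condition, since $M$ is covered by finitely many compact solid tori, each filled by closed transversals. So we may assume that $\F$ is $C^{\infty,0}$, and we need only check the hypothesis of Theorem~\ref{main}.

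An invariant transverse measure defines a class in $H^1(M;\mathbb R)$ that is positive on any closed transversal through its support. Hence a taut foliation of a rational homology sphere has no such measure.

Suppose that $M$ is hyperbolic. By Candel's theorem, $\F$ has a continuous leafwise metric of curvature $-1$; see \cite{Can} and \cite[Chapter 7]{Ca2}. So compact leaves have genus at least two. Let $L$ be a noncompact leaf in a measured minimal set $X$. Then $L$ has polynomial growth \cite{Pl}. Indeed, in the coordinate given by the measure, finitely many translations generate the holonomy of $X$, and at most two points of $X$ on a transversal share a coordinate.

Suppose that $L$ had finite genus. A compact connected subsurface $\Omega\subset L$, with its complementary disks filled in, satisfies
$$\operatorname{area}\Omega\le\operatorname{length}\partial\Omega+2\pi|\chi(\Omega)|.$$
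The injectivity radius of $L$ is bounded below, so $|\chi(\Omega)|\le C\operatorname{length}\partial\Omega+C$. The area $V(R)$ of the ball of radius $R$ would then satisfy $V\le CV'+C$, and would grow exponentially. So $L$ has infinite genus.
\end{proof}

For topological foliations, tautness is usually taken to mean that every leaf meets a closed topological transversal. By Theorem~\ref{leafwise} and \cite{CKR}, a manifold with such a foliation has a $C^{\infty,0}$ foliation that is taut in our sense. This gives the following.

\begin{cor}
Let $M$ be a rational homology sphere or a closed oriented hyperbolic 3-manifold. The following are equivalent.
\begin{enumerate}
\item $M$ has a transversely oriented taut topological foliation.
\item $M$ has a transversely oriented taut $C^1$ foliation.
\item For every $\alpha<1$, $M$ has a transversely oriented taut $C^{1+\alpha}$ foliation. \qed
\end{enumerate}
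\end{cor}

The restriction $\alpha<1$ enters through the inequality $2\lambda<1$ in Proposition~\ref{five}. Our argument does not decide whether every hyperbolic 3-manifold with a taut foliation has one of class $C^2$.

\end{document}
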